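\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bn}{\boldsymbol{\nabla}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dz}{\,\mathrm{d}z}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\dS}{\,\mathrm{d}S}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
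\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Eventual regularity and relaxation to the planar interface for the Mullins--Sekerka evolution in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long-time behavior of BV solutions of the Mullins--Sekerka evolution that differ from a half-space by a finite amount of mass and surface energy. Neither quantity has to be small, and the initial interface need not be a graph or connected. In every ambient dimension $d+1\ge3$, we show that the interface becomes a real analytic graph after a time determined by the initial excess energy, and that it then decays at the optimal algebraic rates. Otto, Schubert, and Westdickenberg obtained graph structure and decay in ambient dimension three, under the additional hypothesis that graphs of small slope evolve smoothly. We assume only the energy inequality. We also identify the self-similar asymptotic profile. Regularity comes from an iteration in which the weak solution is compared, in relative energy, with a sequence of increasingly accurate smooth solutions.
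\end{abstract}

\section{Introduction}

In the Mullins--Sekerka evolution (MS), an interface moves by exchanging mass through a harmonic potential whose boundary values are given by the mean curvature. The flow conserves mass, lowers area, and commutes with the rescaling $(\bx,t)\mapsto(\lambda\bx,\lambda^3t)$. It has no comparison principle, and components of the phases can merge or vanish.

Otto, Schubert, and Westdickenberg \cite{OSW} proved that in $\R^3$ even large perturbations of a plane turn into graphs and flatten at the linear rate. They postulate that graphs of small slope evolve smoothly, and they point out that their way of controlling the slope is not available in higher dimensions. We remove both restrictions.

Let $d\ge2$ and write $\bx=(x,z)\in\R^d\times\R$. The positive phase is a set $\Omega\subseteq\R^{d+1}$ of locally finite perimeter, with reduced boundary $\Gamma$, inner normal $n=(n',n_z)$, and surface measure $S$. Its excess mass and excess energy are
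\[
\V:=\int|\chi|,\quad\text{where }\chi:=\one_\Omega-\one_{\{z>0\}},\qquad\text{and}\qquad \E:=\int_\Gamma(1-n_z)\dS .
\]
We write $\Pi(n):=\Id-n\otimes n$ and use the solution concept of \cite{OSW}.

\begin{definition}
A weak BV solution of MS consists of sets $\Omega(t)$ of locally finite perimeter with $\chi\in C([0,\infty);L^1(\R^{d+1}))$ and a potential $f\in L^2(0,\infty;\dot H^1(\R^{d+1}))$ such that:
\begin{itemize}
\item[(1)] For all $T>0$ and $\phi\in C_c^\infty(\R^{d+1}\times[0,T])$,
\begin{equation}\label{dyn}
\Big[\int\chi\phi\Big]_0^T=\int_0^T\!\!\int\big(\chi\,\partial_t\phi-\bn f\cdot\bn\phi\big)\dt .
\end{equation}
\item[(2)] For almost every $t$ and all $\Xi\in C_c^\infty(\R^{d+1};\R^{d+1})$,
\begin{equation}\label{GT}
\int_\Gamma\Pi(n):\bn\Xi\dS=\int\one_\Omega\Div(f\Xi).
\end{equation}
\end{itemize}
\end{definition}

Of Hypothesis (H) in \cite{OSW} we retain only the integrated energy inequality.

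\begin{quote}
\textbf{Hypothesis (E).} With the dissipation $D:=\int|\bn f|^2$, one has
\[
\E(t_2)+\int_{t_1}^{t_2}D\dt\le\E(t_1)\qquad\text{for all }0\le t_1<t_2 .
\]
\end{quote}

Let $P_r$ and $G_t$ be the convolution kernels on $\R^d$ with symbols $e^{-r|k|}$ and $e^{-2t|k|^3}$. The first is the Poisson kernel, and the second generates the linearized flow. Whether or not $\Gamma$ is a graph, we define
\[
h:=-\int_\R\chi(\cdot,z)\dz,\qquad \bar h:=-\int_\R P_{|z|}*\chi(\cdot,z)\dz .
\]
If $\Omega$ is the region above a graph, then $h$ is its height function. The function $\bar h$ is obtained by sweeping the signed mass onto the plane according to harmonic measure. An index $0$ denotes initial values.

\begin{theorem}[Regularization and relaxation to flat]\label{thm}
Let $d\ge2$. Consider a weak BV solution satisfying \textbf{(E)} with $\V_0<\infty$ and $0<\E_0<\infty$, and set
\[
U_0:=\V_0+\E_0^{\frac{d+1}d},\qquad m:=\int_{\R^d}h_0\dx .
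\]
Then for all $t>0$,
\begin{equation}\label{m1}
\V\ls U_0,\qquad \E\ls\min\Big\{\E_0,\ U_0^2\,t^{-\frac{d+2}3}\Big\}.
\end{equation}
There is a time $T_g\sim\E_0^{3/d}$ such that for $t\ge T_g$ one has $\Omega(t)=\{z>h(x,t)\}$, where $h$ is real analytic in $(x,t)$ and $\norm{\nabla h}_\infty\le1$. For these times and all integers $k\ge0$,
\begin{equation}\label{m2}
D(t)\ls\frac{\E(t/2)}t,\qquad \norm{\nabla^kh}_\infty\ls_kU_0\,t^{-\frac{d+k}3}.
\end{equation}
Finally, for all $t>0$,
\begin{equation}\label{m3}
\norm{h(t)-G_t*\bar h_0}_1\ls U_0^{\frac{d+2}{d+1}}\,t^{-\frac13},
\end{equation}
and as $t\to\infty$, for every $k\ge0$,
\begin{equation}\label{m4}
\norm{h-mG_t}_1+t^{\frac{d+k}3}\norm{\nabla^k(h-mG_t)}_\infty\to0,\qquad
t^{\frac{d+2}3}\E\to\frac{m^2}2\norm{\nabla G_1}_2^2 .
\end{equation}
\end{theorem}

Sets are identified up to null sets, and in \eqref{m2} the potential is redefined on a null set of times.

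\begin{remark}[The case $d=2$]
For $d=2$, the graph property, \eqref{m1}, and \eqref{m2} with $k\le1$ are the conclusions of the main theorem of \cite{OSW}. What is new in this case is that smoothness is proved rather than assumed, together with the bounds for $k\ge2$ and the asymptotics \eqref{m3} and \eqref{m4}.
\end{remark}

\begin{remark}[Scope]
Like \cite{OSW}, we describe a given weak solution and do not construct one for large data. The constant $1$ in front of the dissipation in \textbf{(E)} is essential for our proof. The case $d=1$ is excluded because we use the Sobolev embedding of $\dot H^1(\R^{d+1})$; see \cite{OSW} for reasons to expect that the statement fails there.
\end{remark}

\subsection{Review of literature}

\paragraph{Existence and uniqueness.}
Weak solutions on bounded domains were constructed by Luckhaus and Sturzenhecker \cite{LS}, under an assumption on the convergence of energies, and in a varifold setting by Hensel and Stinson \cite{HS}. For strong solutions in the whole plane, see \cite{EMM}. Fischer, Hensel, Laux, and Simon \cite{FHLS} proved weak--strong uniqueness and stability on bounded domains in ambient dimensions two and three. Our error functional, the transport structure in its time derivative, and the distinction between times of large and small dissipation follow their work. At the latter times they reduce to a graph setting, and this is the step that we have to replace.

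\paragraph{Relaxation rates.}
Algebraic decay to a flat interface for $d=1$ was obtained in \cite{COW}, and with the sharp leading constant in \cite{SWW}. Both results are perturbative. To our knowledge, \cite{OSW} is the only earlier result on relaxation to a plane from large data without graph structure. For convergence to equilibrium in periodic settings, see \cite{JMPS,JMOS,DK}.

\paragraph{Eventual regularity.}
Arya, Jeon, and Julin \cite{AJJ} proved eventual smoothness of flat flows converging to a ball for the volume-preserving mean curvature flow in ambient dimensions two and three. Two ideas from fluid dynamics are close in spirit to our iteration: regularization one scale at a time, as in Silvestre's work \cite{Sil}, and the use of weak--strong uniqueness for $\eps$-regularity by Albritton, Barker, and Prange \cite{ABP}.

\subsection{Discussion of optimality}

In \cite{OSW} the rates are shown to agree with those of the linearization $\partial_th+2|\nabla|^3h=0$. By \eqref{m4}, the rates for $\E$ and $\nabla^kh$ are in fact attained by \emph{every} solution of the nonlinear problem with $m\ne0$. By Proposition~\ref{p:nash} below, the same is then true of the rate $t^{-(d+5)/3}$ for $D$.

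\subsection{Method}

\subsubsection{Graph structure}

A droplet of radius $r$ carries energy of order $r^d$ and dissipation of order $r^{d-3}$. In high dimensions, small droplets are therefore invisible to $\E$ and $D$ at any single time. They are short-lived, however, and we exploit this through an iteration in time.

We measure the distance of $\Omega$ from a smooth solution $g$ by a relative energy $X_g$. A stability estimate controls $X_g$ and the time integral of a relative dissipation $D_g$. After a short waiting time, $D_g$ is therefore not much larger than the initial bound on $X_g$. At such a time, a Caccioppoli inequality shows that most of $X_g$ is carried by a bounded range of frequencies. We add these frequencies to $g$ and restart, which halves the bound on the distance. The waiting times and the corrections are summable, so the weak solution coincides with a smooth one after a finite time.

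The main difficulty is the stability estimate, because $\Gamma$ need not be a graph and may even be dense. We use two facts. First, $f$ is harmonic in each phase in a variational sense that requires no regularity of $\Gamma$ (Lemma~\ref{l:harm}). Second, the part of $\Gamma$ without a lower density bound has capacity controlled by $D_g$ (Lemma~\ref{l:dens}). Together they provide a corrector that cancels the critical error term (Lemma~\ref{l:corr}).

\subsubsection{Relaxation rates}

Here we follow \cite{OSW}: a Nash inequality gives decay as long as $\V$ is bounded, and duality with the linear flow bounds $\V$. The three error terms in Proposition~\ref{p:lin} are those found in \cite[Section~3]{OSW} for the initial layer in $d\le2$. We derive them in every dimension and use them for all times, which also yields \eqref{m3}.

\subsection{Notation and organization}

\begin{notation}[General conventions]
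We write $A\ls B$ or $A=O(B)$ for bounds with a constant depending only on $d$. Boldface gradients and balls refer to $\R^{d+1}$, as do integrals without a domain. Functions of $x$ alone are extended constantly in $z$, but their norms are taken on $\R^d$. We set
\[
N:=d+8,\qquad q:=\tfrac{2(d+1)}{d-1},
\]
so that $\dot H^1(\R^{d+1})\subset L^q$ and $\frac1q+\frac1{d+1}=\frac12$. We fix $\eta\in C_c^\infty((-2,2);[0,1])$ with $\eta=1$ on $[-1,1]$ and put $\vartheta(s):=s\,\eta(s)$. For $a\in L^2(\R^d)$, we denote by $a_\ell$ the Fourier projection of $a$ onto $\{|k|\le1/\ell\}$.

A time $t>0$ is \emph{regular} if \eqref{GT} holds and $t$ is a Lebesgue point of $f:(0,\infty)\to\dot H^1$. Almost every time is regular.
\end{notation}

\begin{notation}[Relative quantities]
For $g\in H^{N+1}(\R^d)$ we write
\[
s:=z-g(x),\qquad \nu:=\frac{\bn s}{|\bn s|},\qquad \kappa:=-\Div\nu,\qquad \omega:=\one_\Omega-\one_{\{s>0\}},
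\]
\[
\E_g:=\int_\Gamma(1-n\cdot\nu)\dS,\qquad \B_g:=\int|\omega|\,(|s|\wedge1),\qquad X_g:=\E_g+\B_g .
\]
For $g=0$ the relative energy is $\E$; the symbol $\E_0$ always means $\E(0)$.
\end{notation}

\paragraph{Organization.}
Section~\ref{S:main} deduces the theorem from three propositions. Section~\ref{S:mass} compares the solution with the linear flow, and Section~\ref{S:graph} proves regularity. Appendix~\ref{A:el} collects facts about sets of finite excess that are used throughout, and Appendix~\ref{A:sm} constructs the smooth comparison solutions.

\section{Central propositions and proof of main theorem}\label{S:main}

The first two propositions concern a solution as in Theorem~\ref{thm}.

\begin{proposition}\label{p:lin}
At any time, and for any $U>0$ with $U\ge\V+\E^{(d+1)/d}$,
\begin{equation}\label{hbar}
\norm{h-\bar h}_1+\big(\V-\norm h_1\big)\ls U\big(\E\,U^{-\frac d{d+1}}\big)^{\frac14}.
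\end{equation}
Moreover, for all $T>0$,
\begin{equation}\label{duh}
\norm{\bar h(T)-G_T*\bar h_0}_1\ls\int_0^T\bigg(\frac{\V^{\frac12}D^{\frac12}}{(T-t)^{\frac13}}+\frac{\E}{(T-t)^{\frac23}}+\frac{\V^{\frac12}\E^{\frac12}}{(T-t)^{\frac56}}\bigg)\dt .
\end{equation}
\end{proposition}

The next statement is the core of the paper. No smallness of $\V_0$ is required.

\begin{proposition}\label{p:reg}
There is $\eps=\eps(d)>0$ such that if $\E_0\le\eps$, then $\Omega(t)=\{z>h(x,t)\}$ for $1<t<3$, with $h$ real analytic and $\norm{\nabla h}_\infty\le1$. For every $k$,
\[
\norm{\nabla h(2)}_{H^k}^2+D(2)\ls_k\E_0 .
\]
\end{proposition}

The last ingredient is the Nash inequality of \cite[Section~5.1]{OSW}. We include a short proof.

\begin{proposition}\label{p:nash}
Let $\Gamma$ be the graph of $h\in L^1\cap H^{N+1}$ with $\norm{\nabla h}_\infty\le1$, and let the trace of $f$ on $\Gamma$ be the mean curvature. Then $\E^{d+5}\ls\V^6D^{d+2}$.
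\end{proposition}

\begin{proof}
Let $H=\Div(\nabla h/\sqrt{1+|\nabla h|^2})$. The trace theorem gives
\[
\E\sim\norm{\nabla h}_2^2\ls-\int_{\R^d}hH\dx\ls\norm h_{\dot H^{-1/2}}D^{\frac12}.
\]
Splitting at frequency $K$ gives $\norm h_{\dot H^{-1/2}}^2\ls K^{d-1}\V^2+K^{-3}\E$. Choose $K^{d+2}=\E/\V^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
\textbf{Step 1: Regularity.} Set $T_g:=4(\E_0/\eps)^{3/d}$. For $t\ge T_g$ we apply Proposition~\ref{p:reg} with initial time $t/2$ and unit of length $(t/4)^{1/3}$. This gives the graph property, analyticity, the slope bound, and
\begin{equation}\label{smooth}
t^{\frac{2k}3}\norm{\nabla^{k+1}h(t)}_2^2+tD(t)\ls_k\E(t/2)\qquad\text{for }t\ge T_g .
\end{equation}

\textbf{Step 2: Decay.} Fix $T$ and let $U:=\sup_{[0,T]}\V+\E_0^{(d+1)/d}$, which is finite. By scaling we may assume $U=1$, so that $\E_0\le1$ and $T_g\ls1$. Hypothesis \textbf{(E)} and Proposition~\ref{p:nash} give $-\dot\E\gs\E^{(d+5)/(d+2)}$ almost everywhere on $[T_g,T]$. Since $\E$ is nonincreasing, it follows that
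\begin{equation}\label{Edec}
\E\ls\min\{\E_0,t^{-\frac{d+2}3}\}\le\E_0^{\frac12}t^{-\frac13}\qquad\text{on }(0,T].
\end{equation}
By \eqref{smooth}, we also have $D\ls\E_0^{1/2}t^{-4/3}$ on $[T_g,T]$.

We insert these bounds in \eqref{duh} with any final time $T'\le T$. By Cauchy--Schwarz and \textbf{(E)}, the times $t\le T_g$ contribute $O(\E_0^{1/2}T_g^{1/6})$ to the first term. Every other contribution is bounded by a constant times
\[
\E_0^{\frac14}\int_0^{T'}(T'-t)^{-\alpha}t^{\alpha-1}\dt\ls\E_0^{\frac14},\qquad\alpha\in\{\tfrac13,\tfrac23,\tfrac56\}.
\]
Together with \eqref{hbar} and $\norm{G_{T'}*\bar h_0}_1\ls\V_0$, this yields $1=U\ls\V_0+\E_0^{1/4}$. Hence $U_0\gs1=U$. As $T$ was arbitrary, this and \eqref{Edec} prove \eqref{m1}. Estimate \eqref{m2} follows from \eqref{smooth}, \eqref{m1}, and Gagliardo--Nirenberg interpolation with $\norm h_1\le\V$.

\textbf{Step 3: Asymptotics.} Now scale so that $U_0=1$. Estimate \eqref{m3} follows from \eqref{m1} for bounded times, so consider a large time $T$. Since $d\ge2$, we have $\E\ls(1+t)^{-4/3}$, and $D\ls t^{-7/3}$ for $t\ge T_g$. Together with $\int_0^\infty D\dt\le1$, this gives $\int_0^\infty D^{1/2}\dt\ls1$. Thus the interval $[0,T/2]$ contributes $O(T^{-1/3}+T^{-2/3}+T^{-1/2})$ to \eqref{duh}, and the interval $[T/2,T]$ contributes $O(T^{-1/2})$. By \eqref{hbar}, $\norm{(h-\bar h)(T)}_1\ls T^{-1/3}$. This proves \eqref{m3}.

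As $\bar h_0\in L^1$ has integral $m$, continuity of translations in $L^1$ gives $\norm{G_t*\bar h_0-mG_t}_1\to0$. The functions $t^{d/3}h(t^{1/3}\cdot,t)$ therefore converge to $mG_1$ in $L^1$. By \eqref{smooth} and \eqref{m1} they are bounded in every $H^k$, so they converge in every $H^k$. Since $\E=\frac12\norm{\nabla h}_2^2\,(1+O(\norm{\nabla h}_\infty^2))$, we obtain \eqref{m4}.
\end{proof}

\section{Control of the excess mass}\label{S:mass}

We first express the potential on the plane $\{z=0\}$ in terms of the interface.

\begin{lemma}\label{l:f}
At a regular time, in the sense of distributions on $\R^d$,
\[
f(\cdot,0)=\Delta h+R_1+\Div R_2,
\]
where $\norm{R_1}_1\le\V^{1/2}D^{1/2}$ and $R_2$ is a vector measure of total variation at most $\E$. Moreover, $\sup_{|z|\le R}|f(\cdot,z)|\in L^2(\R^d)$ for every $R<\infty$.
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(\R^d)$. Identity \eqref{GT2} with $g=0$ and $\Xi=\phi e_z$ reads
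\begin{equation}\label{f0}
\int_{\R^d}f(x,0)\phi\dx=\int\chi\phi\,\partial_zf+\int_\Gamma n_z\,n'\cdot\nabla\phi\dS .
\end{equation}
By \eqref{GG}, $\int_\Gamma n'\cdot\nabla\phi\dS=\int_{\R^d}h\Delta\phi\dx$. So we may take $R_1=\int_\R\chi\partial_zf\dz$ and let $R_2$ be the projection of $(1-n_z)n'\dS$ onto $\R^d$.

By \eqref{surf} and $|n'|^2\le2(1-n_z)$, the right-hand side of \eqref{f0} is continuous in $\phi\in H^N$. Hence $f(\cdot,0)\in H^{-N}\cap\dot H^{1/2}\subset L^2$. The last claim follows from $\partial_zf\in L^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
Write $\chi_z=\chi(\cdot,z)$, and let $\norm{\nabla\chi_z}_1$ denote its total variation. By slicing, Cauchy--Schwarz, and the second bound in \eqref{surf} with $g=0$, rescaled to length $R$,
\begin{equation}\label{slice}
\int_\R(|z|\wedge R)\norm{\nabla\chi_z}_1\dz=\int_\Gamma(|z|\wedge R)|n'|\dS\ls(R\V\E)^{\frac12}+R\E .
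\end{equation}
We will use this in the representation $h-\bar h=\int_\R(P_{|z|}*\chi_z-\chi_z)\dz$.

\textbf{Step 1: Proof of \eqref{hbar}.} Scale so that $U=1$. Take $a$ and $\Sigma$ from Lemma~\ref{l:lip} with $g=0$. Then $\V-\norm h_1\le2|\Sigma|\ls\E$. Also $\norm a_1\ls1$, and so $\norm a_\infty\le R$ for some $R\sim1$. For $|z|>R$ we have $|\chi|\le\one_\Sigma$. For $|z|\le R$ we use
\[
\norm{P_{|z|}*\chi_z-\chi_z}_1\le\int_{\R^d}P_{|z|}(y)\min\{|y|\norm{\nabla\chi_z}_1,2\norm{\chi_z}_1\}\,\mathrm dy
\ls\big(|z|\norm{\nabla\chi_z}_1\norm{\chi_z}_1\big)^{\frac12}.
\]
Cauchy--Schwarz and \eqref{slice} now give $\norm{h-\bar h}_1\ls\E^{1/4}$.

\textbf{Step 2: Proof of \eqref{duh}.} We claim that
\begin{equation}\label{duh2}
\bar h(T)-G_T*\bar h_0=2\int_0^T|\nabla|G_{T-t}*\big(R_1+\Div R_2+\Delta(h-\bar h)\big)\dt .
\end{equation}
Let us first estimate the right-hand side in $L^1$. A dyadic decomposition of the symbol gives the standard bounds $\norm{\nabla^i|\nabla|^lG_\tau}_1\ls\tau^{-(i+l)/3}$ for $i+l\le3$. The terms with $R_1$ and $R_2$ thus produce the first two terms of \eqref{duh}. For the kernel $K=\nabla|\nabla|G_\tau$ we have
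\[
\norm{P_{|z|}*K-K}_1\le\min\{2\norm K_1,|z|\,\norm{|\nabla|K}_1\}\ls\tau^{-1}\big(|z|\wedge\tau^{\frac13}\big).
\]
We move one derivative onto $\chi_z$ and apply \eqref{slice} with $R=\tau^{1/3}$ to get
\[
\norm{|\nabla|G_\tau*\Delta(h-\bar h)}_1\ls\tau^{-\frac56}(\V\E)^{\frac12}+\tau^{-\frac23}\E .
\]
So the integral in \eqref{duh2} converges in $L^1$ and obeys the bound \eqref{duh}.

To prove \eqref{duh2}, let $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$ and $\phi=G_{T-t}*\psi$. The extension $P_{|z|}*\phi$ is Lipschitz and decays rapidly, so it is admissible in \eqref{dyn}. It is harmonic for $z\neq0$, and hence
\[
\Big[\int_{\R^d}\bar h\phi\dx\Big]_0^T=\int_0^T\!\!\int_{\R^d}\big(\bar h\,\partial_t\phi+2f(x,0)|\nabla|\phi\big)\dx\dt .
\]
By $\partial_t\phi=-2\Delta|\nabla|\phi$ and Lemma~\ref{l:f}, this is \eqref{duh2} tested with $\psi$. The two sides of \eqref{duh2} are thus $L^1$ functions whose Fourier transforms agree away from the origin, so they are equal.
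\end{proof}

\section{Entering the graph setting}\label{S:graph}

We state three lemmas, deduce Proposition~\ref{p:reg} from them, and then turn to their proofs. The first lemma supplies the comparison solutions and is proved in Appendix~\ref{A:sm}.

\begin{lemma}[Smooth solutions]\label{l:sm}
There is $\delta_0>0$ with the following property. To each $t_0\in[0,3)$ and $g^0\in H^{N+1}$ with $\norm{\nabla g^0}_{H^N}\le\delta_0$ one can assign $g\in C([t_0,3];H^{N+1})\cap C^1([t_0,3];H^{N-3})$ with $g(t_0)=g^0$ and a potential $\varphi\in C([t_0,3];\dot H^1)$ that solve MS:
\begin{equation}\label{strong}
\varphi(x,g)=\kappa,\qquad\int\bn\varphi\cdot\bn\phi=\int_{\R^d}\partial_tg\;\phi(x,g)\dx\quad\text{for }\phi\in C_c^\infty(\R^{d+1}).
\end{equation}
The assignment is compatible with restarting at a later time. The function $g$ is real analytic for $t_0<t<3$, and for any two such solutions
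\begin{equation}\label{sm1}
(t-t_0)^k\norm{\nabla^{k+1}g(t)}_{H^N}\ls_k\norm{\nabla g^0}_{H^N},\qquad
\norm{(g-\tilde g)(t)}_{H^{N+1}}\ls\norm{g^0-\tilde g^0}_{H^{N+1}} .
\end{equation}
Let $\beta:=\partial_tg/|\bn s|^2$, and let $\xi:=\beta\bn s$ be the velocity vector. If $\norm{\nabla g(t)}_{H^N}\le\delta$, then at time $t$
\begin{gather}
\norm{\bn\varphi}_2+\norm{(\varphi,\bn\varphi,\partial_t\varphi)}_\infty+\norm{(\beta,\xi)}_{H^{N-3}}\ls\delta,\label{sm2}\\
|\varphi-\kappa|+|(\partial_t+\xi\cdot\bn)(\varphi-\kappa)|\ls\delta\,(|s|\wedge1).\label{sm3}
\end{gather}
For each $R$, the function $\sup_{|s|\le R}(|\varphi|+|\partial_t\varphi|)$ is bounded in $L^2(\R^d)$, uniformly in $t$.
\end{lemma}

From now on, $\delta\in(0,\delta_0/2)$ is a sufficiently small constant depending only on $d$. \emph{Implicit constants do not depend on $\delta$.} We call a solution from Lemma~\ref{l:sm} \emph{flat} if $\norm{\nabla g}_{H^N}\le\delta$ on $[t_0,3]$. For a flat solution we set
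\[
u:=f-\varphi,\qquad j:=\bn u+\omega\xi,\qquad D_g:=\int|j|^2,\qquad Y_g:=X_g+D_g .
\]
The term $\omega\xi$ compensates for the fact that $\bn f$ and $\bn\varphi$ jump across different surfaces.

\begin{lemma}[Stability]\label{l:stab}
If $g$ is flat and $X_g(t_0)\le\delta^5$, then
\[
\sup_{[t_0,3]}X_g+\int_{t_0}^3D_g\dt\ls X_g(t_0).
\]
\end{lemma}

\begin{lemma}[Improvement of the approximation]\label{l:imp}
Let $\gamma:=\frac1{4N}$. If $g$ is flat, then at every regular time with $Y_g\le\delta^4$ there is $v\in H^{N+1}$ such that
\[
\norm v_{H^{N+1}}\ls Y_g^{\frac14},\qquad X_{g+v}\ls\delta X_g+Y_g^{1+\gamma}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:reg}]
\textbf{Step 1: Iteration.} At time $t_0=0$, let $a\in L^1\cap L^\infty$ be given by Lemma~\ref{l:lip} with $g=0$. Let $g_0$ be the smooth solution whose datum is the low-frequency part $a_1$. By \eqref{lip1}, \eqref{lip2}, and \eqref{sm1}, there is $C_0=C_0(d)$ with
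\[
\sup_{[0,3]}\norm{\nabla g_0}_{H^N}^2+X_{g_0}(0)\le C_0\eps .
\]
Put $\eps_k:=2^{-k}C_0\eps$. For small $\eps$, we construct times $t_k\le1$ and flat solutions $g_k$ on $[t_k,3]$ such that
\begin{equation}\label{ind}
X_{g_k}(t_k)\le\eps_k,\qquad 0<t_{k+1}-t_k\le\eps_k^{\gamma/2},\qquad\sup_{[t_{k+1},3]}\norm{g_{k+1}-g_k}_{H^{N+1}}\ls\eps_k^{1/8}.
\end{equation}

Suppose that $t_k$ and $g_k$ have been found. Lemma~\ref{l:stab} provides a regular time $t_{k+1}\in(t_k,t_k+\eps_k^{\gamma/2})$ at which $X_{g_k}\ls\eps_k$ and $Y_{g_k}\ls\eps_k^{1-\gamma/2}$. At this time, Lemma~\ref{l:imp} gives $v$ with $\norm v_{H^{N+1}}\ls\eps_k^{1/8}$ and
\[
X_{g_k+v}\le C\delta\eps_k+C\eps_k^{1+\gamma/4}\le\eps_{k+1},
\]
provided that first $\delta$ and then $\eps$ are chosen small. Let $g_{k+1}$ be the solution with datum $g_k(t_{k+1})+v$. The last bound in \eqref{ind} follows from \eqref{sm1}. The sums $\sum_k\eps_k^{\gamma/2}$ and $\sum_k\eps_k^{1/8}$ tend to zero with $\eps$, so $t_{k+1}\le1$ and $g_{k+1}$ is flat.

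\textbf{Step 2: Passage to the limit.} By \eqref{ind} and \eqref{sm1}, the $g_k$ converge in $C([1,3];H^{N+1})$ to a flat solution $g$. For every $t\in[1,3]$, Lemma~\ref{l:stab} gives $\B_{g_k}(t)\ls\eps_k$, so $\B_g(t)=0$ by Fatou's lemma. Hence $\Omega(t)=\{z>g\}$ and $h=g$. By \eqref{dyn} and \eqref{strong}, $f-\varphi\in\dot H^1$ is harmonic, and thus zero, for almost every $t\in[1,3]$.

\textbf{Step 3: Linear bounds.} Let $K:=\sup_{1<t\le2}(t-1)^N\norm{\nabla h(t)}_{H^N}<\infty$. Restarting at time $(1+t)/2$ and using \eqref{sm1}, we find $(t-1)^{N+1}\norm{\nabla h(t)}_{H^{N+1}}\ls K$. Interpolation with $\norm{\nabla h}_2\ls\E_0^{1/2}$ gives $K^{N+1}\ls\E_0^{1/2}K^N$, that is, $K\ls\E_0^{1/2}$. We conclude by restarting at time $3/2$ and using \eqref{sm1} and \eqref{sm2}.
\end{proof}

\subsection{Density bounds outside a set of small capacity}

The next lemma rests on the monotonicity formula \cite[Section~17]{Sim}, with the curvature term treated as a bulk integral as in Sch\"atzle's work \cite{Sch}. In high dimensions this integral cannot be controlled at every point, so we estimate the exceptional set.

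\begin{lemma}\label{l:dens}
There is $\theta=\theta(d)\in(0,1)$ with the following property. Assume \eqref{GT}, $\V<\infty$, and $\E+D\le\theta^3$, and set $J:=\int(|\bn f|-\theta)_+^2$. Then there are countably many balls $\bB_i$ with radii $\rho_i\le1$ such that, with $\Gamma_*:=\Gamma\setminus\bigcup_i\bB_i$,
\begin{gather}
\sum_i\rho_i^{d-1}\ls J,\qquad S(\Gamma\setminus\Gamma_*)\ls J^{\frac d{d-1}},\label{d1}\\
S(\bB_r(\bx))\gs r^d\qquad\text{for }\bx\in\Gamma_*,\ r\le1,\label{d2}\\
S(\{n_z\le\tfrac14\})\ls S(\{|n'|\ge\theta\})+J^{\frac d{d-1}}.\label{d3}
\end{gather}
\end{lemma}

\begin{proof}
Within the proof, constants are independent of $\theta$, which is fixed at the end.

\textbf{Step 1: Almost monotonicity.} For $\bx\in\Gamma$ let $\rho(\bx)$ be the largest $r>0$ with
\[
\int_{\bB_r(\bx)}(|\bn f|-\theta)_+^2\ge\theta^2r^{d-1},
\]
and let $\rho(\bx)=0$ if there is none. Since $J\le\theta^3$, we have $\rho\le\frac1{20}$ for small $\theta$. Translate $\bx$ to the origin. For $\rho<r\le1$ we have $r\fint_{\bB_r}|\bn f|\ls\theta$. Also $\fint_{\bB_1}|f|\ls\norm f_q\ls\theta$. Summing Poincar\'e's inequality over dyadic radii gives
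\begin{equation}\label{flog}
\fint_{\bB_r}\big(|f|+r|\bn f|\big)\ls\theta\log(2/r)\qquad\text{for }\rho<r\le1 .
\end{equation}

Let $\phi(\by)=c(1-|\by|^2)_+^2$, normalized by $\int_{\R^d}\phi(x,0)\dx=1$, and define
\[
\Theta(r):=r^{-d}\int_\Gamma\phi(\by/r)\dS,\qquad
W(r):=4c\,r^{-d-3}\int_\Gamma\big(1-|\by|^2/r^2\big)_+(n\cdot\by)^2\dS .
\]
Testing \eqref{GT} with $\Xi=\phi(\by/r)\by$ gives $\Theta'=W-r^{-d-1}\int\one_\Omega\Div(f\Xi)$. By \eqref{flog}, the last term is $O(\theta\log(2/r))$, whose integral over $(0,1)$ is $O(\theta)$. Furthermore, $\phi(x,z)\le\phi(x,0)$ and \eqref{GG} imply $\Theta(1)\le1+c\,\E$. Hence
\begin{equation}\label{upper}
\Theta(r)\le1+C\theta\quad\text{and}\quad S(\bB_{r/2})\ls r^d\qquad\text{for }\rho<r\le1.
\end{equation}
If $\rho=0$, we can also use that $\Theta(0+)=1$ on the reduced boundary, and we obtain
\begin{equation}\label{pinch}
\sup_{0<r\le1}|\Theta(r)-1|+\int_0^1W\,\mathrm dr\ls\theta .
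\end{equation}

\textbf{Step 2: The exceptional balls.} By Vitali's covering lemma, the balls $\bB_{\rho(\bx)}(\bx)$ with $\rho(\bx)>0$ contain a disjoint subfamily whose fivefold enlargements $\bB_i$ cover all of them. Disjointness gives $\sum\rho_i^{d-1}\ls\theta^{-2}J$, and \eqref{upper} gives $S(\bB_i)\ls\rho_i^d$. This proves \eqref{d1}. On $\Gamma_*$ we have $\rho=0$, so \eqref{d2} follows from \eqref{pinch}.

\textbf{Step 3: Orientation.} Let $\bx\in\Gamma_*$ with $n_z(\bx)\le\frac14$, again translated to the origin. The continuous function $\Psi(r):=r^{-d}\int_\Gamma\phi(\by/r)n_z\dS$ satisfies $\Psi(0+)\le\frac14$ and $\Psi(\frac1{10})\ge\Theta(\frac1{10})-C\E>\frac12$. Choose $r\le\frac1{10}$ with $\Psi(r)=\frac12$. We claim that
\begin{equation}\label{height}
\int_{\Gamma\cap\bB_r}z^2\dS\gs r^{d+2}.
\end{equation}
Otherwise, after rescaling, there would be a sequence of sets with bounded perimeter in $\bB_1$ (by \eqref{upper}), with $\Psi(1)=\frac12$, and with $\int_{\Gamma\cap\bB_1}z^2\dS\to0$. A subsequence converges in $L^1(\bB_1)$. By lower semicontinuity, the limiting characteristic function is constant on each of the half-balls $\bB_1\cap\{\pm z>0\}$. So the limit has $\Psi(1)\in\{-1,0,1\}$. This is a contradiction, because $\Psi(1)=-\int\one_\Omega\partial_z\phi$ passes to the limit.

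On $\Gamma\cap\bB_r$ we have $|z|\le|n\cdot\by|+r|n'|$. By \eqref{pinch},
\[
\int_{\Gamma\cap\bB_r}(n\cdot\by)^2\dS\ls r^{d+2}\int_{2r}^{3r}W\ls\theta r^{d+2}.
\]
For small $\theta$, \eqref{height} and \eqref{upper} therefore imply $S(\bB_r\cap\{|n'|\ge\theta\})\gs r^d\gs S(\bB_{5r})$. A second application of Vitali's lemma, together with \eqref{d1}, proves \eqref{d3}.
\end{proof}

We will apply the lemma as follows. Let $g$ be flat, and consider a regular time with $X_g\le\delta^4$. By \eqref{tr2} and \eqref{sm2},
\begin{equation}\label{crude}
\norm{\omega\xi}_2^2\ls\delta^2\B_g^{\frac12}\le\delta^4 .
\end{equation}
If in addition $D_g\le\delta^2$, then $D\ls\delta^2$, and \eqref{lip2} with $v=-g$ gives $\E\ls\delta^2$. Moreover, $|\bn f|\le|j|+C\delta$. For small $\delta$ we conclude:
\begin{equation}\label{applies}
\text{if $X_g\le\delta^4$ and $D_g\le\delta^2$, then Lemma~\ref{l:dens} applies and $J\le D_g$.}
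\end{equation}

\subsection{Harmonicity and the corrector}

\begin{lemma}\label{l:harm}
Let $t$ be regular. If $\zeta\in H^1(\R^{d+1})$ vanishes almost everywhere in $\Omega(t)$, or almost everywhere in its complement, then $\int\bn f(t)\cdot\bn\zeta=0$.
\end{lemma}

\begin{proof}
By considering positive and negative parts, we may assume $\zeta\ge0$. Since $0\le\one_\Omega\le1$, the function $\tau\mapsto\int\zeta\chi(\tau)$ has a global extremum at $\tau=t$. By density, \eqref{dyn} holds for time-independent test functions in $H^1$. As $t$ is a Lebesgue point of $f$, the function is differentiable at $t$ with derivative $-\int\bn f(t)\cdot\bn\zeta$.
\end{proof}

The bound \eqref{crude} is not linear in $X_g$, so $\omega\xi$ cannot be treated as an error term. It is, however, close to a gradient with a useful orthogonality property.

\begin{lemma}[Corrector]\label{l:corr}
Let $g$ be flat. At a regular time with $X_g\le\delta^4$ there are $\zeta,\psi\in H^1(\R^{d+1})$ with
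\begin{gather}
\norm\psi_{H^1}\ls Y_g^{\frac12},\qquad|\zeta|\ls\delta\big(|\omega|(|s|\wedge1)+|\psi|\big),\qquad\norm{\bn\zeta-\omega\xi}_2\ls\delta Y_g^{\frac12},\label{c1}\\
\int\big(j\cdot\bn\zeta+\omega\zeta\Div\xi\big)=0 .\label{c2}
\end{gather}
In particular, $w:=u+\zeta$ satisfies
\begin{equation}\label{c3}
\norm{\bn w-j}_2\ls\delta Y_g^{\frac12},\qquad\norm w_q+\norm{\bn w}_2\ls Y_g^{\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
If $D_g>\delta^2$, then $\zeta=\psi=0$ works by \eqref{crude}. So we may assume that \eqref{applies} is in force.

\textbf{Step 1: Extension of $\vartheta(s)$ from $\Gamma$.} Take $a$ from Lemma~\ref{l:lip}. The function $\sigma:=\eta(s)(s-a)$ is bounded and Lipschitz, with dimensional constants. We cover $\Gamma\cap\{\sigma\ne0\}$ by two countable families of balls. To each ball we attach a Lipschitz cut-off with values in $[0,1]$ that equals $1$ on the ball and vanishes outside its double.

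The first family consists of the balls $\bB_i$ of Lemma~\ref{l:dens}. For each of them, the product of $\sigma$ with the cut-off has squared $H^1$ norm $O(\rho_i^{d-1})$. By \eqref{d1}, these add up to $O(D_g)$.

For the second family, consider $\bx\in\Gamma_*$ with $\sigma(\bx)\ne0$, and let $r=c\,|s-a|(\bx)$. Here $c=c(d)$ is so small that $r\le1$ and $s\ne a$ throughout $\bB_r(\bx)$. By Vitali's lemma, we choose disjoint balls of this kind, with radii $r_i$, whose fivefold enlargements cover all such points. These enlargements form the second family. By \eqref{d2} and \eqref{lip1},
\[
\sum_ir_i^d\ls S(\{s\ne a\})\ls\E_g .
\]
On the support of the $i$th cut-off we have $|\sigma|\ls r_i$. So the product of $\sigma$ with this cut-off has squared $H^1$ norm $O(r_i^{d+1})$, and these add up to $O(\E_g)$.

Enumerate all cut-offs, let $\lambda_l$ be the maximum of the first $l$, and set $\psi_l:=\eta(s)a+\lambda_l\sigma$. These functions are Lipschitz, uniformly bounded, and supported in $\{|s|\le2\}$. The squared $H^1$ norm of $\lambda_l\sigma$ is at most the sum of the squared norms just estimated, so $\norm{\psi_l}_{H^1}^2\ls Y_g$. Thus $\psi_l$ converges pointwise and weakly in $H^1$ to some $\psi$ that obeys the same bound. At every point of $\Gamma$ we have $\psi_l=\vartheta(s)$ for all large $l$.

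\textbf{Step 2: Definition of $\zeta$.} Set
\[
F^-:=\min\{\vartheta(s),0\}-\min\{\psi,0\},\qquad F^+:=\max\{\vartheta(s),0\}-\max\{\psi,0\},
\]
and define $F^\pm_l$ in the same way with $\psi_l$ in place of $\psi$. In the identity
\[
\bn(\one_\Omega F_l^\pm)=\one_\Omega\bn F_l^\pm+F_l^\pm\,n\dS,
\]
the surface term tends to zero locally, by dominated convergence. Hence $\one_\Omega F^-$ and $\one_{\Omega^c}F^+$ belong to $H^1_{\rm loc}$, with gradients $\one_\Omega\bn F^-$ and $\one_{\Omega^c}\bn F^+$. Their difference $F:=\one_\Omega F^--\one_{\Omega^c}F^+$ satisfies
\[
F=\omega\vartheta(s)+O(|\psi|),\qquad\bn F=\omega\vartheta'(s)\bn s+O(|\bn\psi|).
\]
Let $\zeta:=\beta F$. Since $\xi=\beta\bn s$ and $\vartheta'=1$ on $[-1,1]$, the bounds \eqref{c1} follow from \eqref{sm2}. Together with \eqref{crude}, they show that $\one_\Omega\zeta$ and $\one_{\Omega^c}\zeta$ both belong to $H^1$.

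\textbf{Step 3: Orthogonality.} Lemma~\ref{l:harm}, applied to $\one_\Omega\zeta$ and $\one_{\Omega^c}\zeta$, gives $\int\bn f\cdot\bn\zeta=0$. The fields $\zeta\xi$ and $\one_\Omega\zeta\xi$ are supported in $\{|s|\le2\}$ and belong to $W^{1,1}$. Thus $\int\one_\Omega\Div(\zeta\xi)=0$, and
\[
\int\omega\Div(\zeta\xi)=-\int_{\{s>0\}}\Div(\zeta\xi)=\int_{\R^d}\partial_tg\;\zeta(x,g)\dx\overset{\eqref{strong}}=\int\bn\varphi\cdot\bn\zeta=-\int\bn u\cdot\bn\zeta .
\]
This is \eqref{c2}.
\end{proof}

\subsection{Proof of Lemma~\ref{l:stab}}

We first assume that $\bar X:=\sup_{[t_0,t_1]}X_g\le\delta^4$ and work on $[t_0,t_1]$. At regular times $\int|\omega f|<\infty$, by Lemma~\ref{l:f} and because $\chi\in L^1\cap L^\infty$ and $g\in L^2\cap L^\infty$.

\medskip\noindent\textbf{Step 1: A modified relative energy.} We apply \eqref{GG}, relative to the flat plane, to $e_z-\nu$ multiplied by a horizontal cut-off. Removing the cut-off gives
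\begin{equation}\label{Eg}
\E_g=\E+\int_{\R^d}(1-\nu_z+h\kappa)\dx=\E-A(g)-\int\omega\kappa ,
\end{equation}
where $A(g):=\int_{\R^d}(|\bn s|-1)\dx$. We replace $\kappa$ by its harmonic extension and consider
\[
\mathcal F:=\E_g-\int\omega(\varphi-\kappa)=\E-\int\chi\varphi-A(g)-\int_{\R^d}\int_0^{g}\varphi\dz\dx .
\]
By \eqref{sm3}, $|\mathcal F-\E_g|\ls\delta\B_g$. The function $\varphi$ is bounded and Lipschitz in space-time and lies in $C([t_0,3];\dot H^1)$, so it is admissible in \eqref{dyn} by cut-off and mollification. Using \textbf{(E)}, the identity $\frac{\mathrm d}{\mathrm dt}A(g)=-\int_{\R^d}\kappa\,\partial_tg\dx$, and $\varphi(x,g)=\kappa$, we obtain
\[
\mathcal F(t)-\mathcal F(t_0)\le\int_{t_0}^t\mathcal R,\qquad\text{where}\quad\mathcal R:=-\int\bn f\cdot\bn u-\int\omega\,\partial_t\varphi .
\]
At a regular time, $u\in\dot H^1$ has an $L^2$ trace on the graph of $g$, so it may be used in \eqref{strong}. This gives
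\begin{equation}\label{R}
\mathcal R=-\int|\bn u|^2-\int_{\R^d}\partial_tg\;u(x,g)\dx-\int\omega\,\partial_t\varphi .
\end{equation}

\noindent\textbf{Step 2: Use of the curvature condition.} Let
\[
Q:=(\Div\xi)\nu-(\nu\cdot\bn)\xi-\Pi(\nu)\sum_i\nu_i\bn\xi_i,\qquad e:=\Pi(n):\bn\xi-Q\cdot n .
\]
Expanding $n\otimes n$ around $\nu\otimes\nu$ and using $1-n\cdot\nu=\frac12|n-\nu|^2$ shows that $|e|\ls|\bn\xi|\,|n-\nu|^2$. In particular $Q\cdot\nu=\Pi(\nu):\bn\xi$. The first variation formula for the graph of $g$ therefore reads $\int_{\R^d}Q\cdot\bn s\dx=-\int_{\R^d}\kappa\,\xi\cdot\bn s\dx$. Combining it with \eqref{GG} for $Q$ and \eqref{GT2} for $\xi$, we get
\begin{equation}\label{relGT}
-\int_{\R^d}(\xi\cdot\bn s)\,u(x,g)\dx=\int_\Gamma e\dS-\int\omega\Div(Q+f\xi).
\end{equation}
More precisely, this argument proves \eqref{relGT} for any smooth compactly supported field $\xi(x)$. Both sides are continuous in $\xi\in H^{N-3}$, by \eqref{tr2} and Lemma~\ref{l:f}. So \eqref{relGT} holds for the velocity vector, for which $\xi\cdot\bn s=\partial_tg$.

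Differentiating $(\partial_t+\xi\cdot\bn)s=0$ gives $(\partial_t+\xi\cdot\bn)\nu=-\Pi(\nu)\sum_i\nu_i\bn\xi_i$. Consequently
\[
Q_i=\partial_t\nu_i-\kappa\xi_i+\sum_l\partial_l(\xi_l\nu_i-\nu_l\xi_i),\qquad\Div Q=-\partial_t\kappa-\Div(\kappa\xi).
\]
We insert this and \eqref{relGT} in \eqref{R}, write $f-\kappa=u+(\varphi-\kappa)$, and use \eqref{sm3}:
\begin{align*}
\mathcal R&=-\int|\bn u|^2-\int\omega\Big(\partial_t(\varphi-\kappa)+\Div\big((f-\kappa)\xi\big)\Big)+O(\delta\E_g)\\
&=-\int\big(j\cdot\bn u+\omega u\Div\xi\big)+O(\delta X_g).
\end{align*}

By \eqref{c2}, we may replace $u$ by $w$ in the last integral. By \eqref{c3}, $\int j\cdot\bn w=D_g+O(\delta Y_g)$. For the remaining term, we use \eqref{tr1} with the function $\eta(s)w\Div\xi$ on $\{|s|\le1\}$, noting that $\Div\xi\in L^{d+1}\cap L^\infty(\R^d)$. On $\{|s|>1\}$ we use H\"older's inequality. The result is
\[
\int|\omega w\Div\xi|\ls\delta\big(\B_g^{\frac12}+\B_g^{1-\frac1q}\big)\big(\norm w_q+\norm{\bn w}_2\big)\ls\delta Y_g .
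\]
Thus $\mathcal R\le-\frac12D_g+C\delta X_g$, and for $t\le t_1$,
\begin{equation}\label{s1}
\E_g(t)+\int_{t_0}^tD_g\ls X_g(t_0)+\delta\bar X .
\end{equation}

\noindent\textbf{Step 3: The bulk term.} Equations \eqref{dyn} and \eqref{strong} say that $\partial_t\omega=\Div(j-\omega\xi)$. By \eqref{tr1} and density, every $\phi\in H^2(\R^{d+1})$ therefore satisfies
\[
\Big|\int\omega(t)\phi\Big|\ls\Big(X_g(t_0)^{\frac12}+\int_{t_0}^tD_g^{\frac12}+\delta\bar X^{\frac12}\Big)\norm\phi_{H^2}
\overset{\eqref{s1}}\ls\big(X_g(t_0)+\delta\bar X\big)^{\frac12}\norm\phi_{H^2}.
\]
Take $a$ and $\Sigma$ from Lemma~\ref{l:lip} at time $t$, and choose $\phi=a_1\,\eta(z-g(x,t))$. Then $\norm\phi_{H^2}\ls\norm{a_1}_2$. Since $|a|\le1$,
\[
\int\omega(t)\phi=-\int_{\R^d}a\,a_1\dx+O(|\Sigma|^{\frac12}\norm\phi_2)=-\norm{a_1}_2^2+O(\E_g^{\frac12}\norm{a_1}_2).
\]
Hence $\norm{a_1}_2^2\ls X_g(t_0)+\delta\bar X$. We also have $\norm{a-a_1}_2^2\le\norm{\nabla a}_2^2\ls\E_g$. So \eqref{lip2} with $v=0$ and \eqref{s1} give $\B_g(t)\ls X_g(t_0)+\delta\bar X$. Adding \eqref{s1} and absorbing $\delta\bar X$ proves the assertion on $[t_0,t_1]$. In particular $\bar X\le C\delta^5\le\delta^4/2$.

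\medskip\noindent\textbf{Step 4: Continuation.} By \eqref{Eg}, $\E_g-\E$ is continuous in time. So is
\[
\B_g=-\int\chi\,\operatorname{sign}(s)(|s|\wedge1)+\int_{\R^d}\int_0^{|g|}(r\wedge1)\,\mathrm dr\dx .
\]
Thus $X_g$ is the sum of a continuous function and a nonincreasing one. There is therefore $\tau>0$ such that $X_g(t')\le X_g(t)+\delta^4/2$ whenever $t\le t'\le t+\tau$. Starting from $t_1=t_0$, we can increase $t_1$ in steps of length $\tau$ until we reach $t_1=3$. \qed

\subsection{Proof of Lemma~\ref{l:imp}}

Write $X=X_g$ and $Y=Y_g$. We may assume $Y>0$. Take $a$ and $\Sigma$ from Lemma~\ref{l:lip}, and set
\[
\ell:=Y^\gamma,\qquad v:=a_\ell,\qquad b:=a-v,\qquad\tilde g:=g+v .
\]
A tilde marks the quantities $s,\nu,\kappa,\omega$ associated with $\tilde g$. We have $\norm v_{H^{N+1}}\ls\ell^{-N}\norm a_{H^1}\ls Y^{1/4}$. Hence $\norm{\nabla\tilde g}_{H^N}\ls\delta$ and $\norm b_\infty\le1$. Since $\norm b_2\le\ell\norm{\nabla a}_2$ and $Y^{1/d}\le\ell^2$, Lemma~\ref{l:lip} gives
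\begin{equation}\label{i1}
X_{\tilde g}\ls X,\qquad\B_{\tilde g}+|\Sigma|\ls\ell^2X .
\end{equation}
It remains to show that $\E_{\tilde g}\ls\delta X+\ell Y$.

\medskip\noindent\textbf{Step 1: Reduction to the tilt excess.} By \eqref{applies}, Lemma~\ref{l:dens} applies, and $J^{d/(d-1)}\le\ell Y$. Where $n_z>\frac14$ we have $1-n\cdot\tilde\nu\le1-(n\cdot\tilde\nu)^2$. Where $|n'|\ge\theta$ we have $1-(n\cdot\tilde\nu)^2\ge\theta^2/2$. So \eqref{d3} yields
\[
\E_{\tilde g}\ls\int_\Gamma\big(1-(n\cdot\tilde\nu)^2\big)\dS+\ell Y .
\]
No point of $\Gamma_*$ has $|\tilde s|\ge1$, since otherwise \eqref{d2} and \eqref{surf} would give $X_{\tilde g}\gs1$. By \eqref{d1}, it follows that $S(\{|\tilde s|\ge1\})\ls\ell Y$. Therefore
\begin{equation}\label{i2}
\E_{\tilde g}\ls|I|+\ell Y,\qquad\text{where}\quad I:=\int_\Gamma\vartheta'(\tilde s)\big(1-(n\cdot\tilde\nu)^2\big)\dS .
\end{equation}

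\noindent\textbf{Step 2: Caccioppoli identity.} Let $M:=\tilde\nu_z\tilde\nu=\bn\tilde s/|\bn\tilde s|^2$ and $\Xi:=\vartheta(\tilde s)M$. Since $\Pi(\tilde\nu):\bn M=-\tilde\nu_z\tilde\kappa$,
\[
\Pi(n):\bn\Xi=\vartheta'(\tilde s)\big(1-(n\cdot\tilde\nu)^2\big)-\vartheta(\tilde s)\tilde\kappa\,n_z+O\big(\delta\,|\vartheta(\tilde s)|\,|n-\tilde\nu|\big).
\]
By \eqref{surf} and \eqref{i1}, the last term integrates to $O(\delta X)$. We use \eqref{GT2} for $\Xi$ and \eqref{GG} for $\vartheta(\tilde s)\tilde\kappa\,e_z$. Both fields vanish on the graph of $\tilde g$, so
\[
I=\underbrace{\int\tilde\omega\,\vartheta(\tilde s)\Div(fM)}_{=:I_1}+\underbrace{\int\tilde\omega\,\vartheta'(\tilde s)(f-\tilde\kappa)}_{=:I_2}+\,O(\delta X).
\]
To justify this, multiply both fields by $\eta(|x|/R)$. Because $|\Pi(n)M|\ls|n-\tilde\nu|$, the derivative of the cut-off contributes $O(R^{-1}(X+\int|\tilde\omega f|))$, which vanishes as $R\to\infty$.

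\medskip\noindent\textbf{Step 3: Error terms.} Write $f=\varphi+w-\zeta$ as in Lemma~\ref{l:corr}. On $\{|\tilde s|\le2\}$ we have
\[
|\Div(fM)|\ls\delta+|j|+|w\Div M|+|\zeta|,
\]
and there the last three terms have $L^2$ norm $O(Y^{1/2})$. Hence
\[
|I_1|\ls\delta\B_{\tilde g}+\B_{\tilde g}^{\frac12}Y^{\frac12}\ls\ell Y .
\]

In $I_2$ we decompose $f-\tilde\kappa=(w+\kappa-\tilde\kappa)+(\varphi-\kappa)-\zeta$. By \eqref{sm3}, the inequality $|s|\le|\tilde s|+|v|$, and \eqref{tr2}, we have $\int|\tilde\omega||\varphi-\kappa|\ls\delta X$. By \eqref{c1} and \eqref{tr1},
\[
\int|\tilde\omega\zeta|\ls\delta\B_g+\B_{\tilde g}^{\frac12}Y^{\frac12}\ls\delta X+\ell Y .
\]
In the remaining part of $I_2$ we replace $\tilde\omega$ by $\one_{\{\tilde s>b\}}-\one_{\{\tilde s>0\}}$. The two functions differ only on $\Sigma$, so the error is $O(|\Sigma|^{1-1/q}\norm w_q+\delta|\Sigma|)=O(\ell Y)$. Since $|b|\le1$, we arrive at
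\[
I_2=-\int_0^1\!\!\int_{\R^d}b\;w(x,\tilde g+\lambda b)\dx\,\mathrm d\lambda+\int_{\R^d}b\,(\tilde\kappa-\kappa)\dx+O(\delta X+\ell Y).
\]

\noindent\textbf{Step 4: Main terms.} The functions $\tilde g+\lambda b$ are uniformly Lipschitz, so the trace theorem gives $\norm{w(\cdot,\tilde g+\lambda b)}_{\dot H^{1/2}}\ls Y^{1/2}$. As $b$ contains only frequencies above $1/\ell$, we have $\norm b_{\dot H^{-1/2}}\le\ell^{3/2}\norm{\nabla a}_2$. The first term is therefore $O(\ell Y)$.

The second term equals $\int_{\R^d}\nabla b\cdot(\tilde\nu'-\nu')\dx$, and $\tilde\nu'-\nu'=-\nabla v+O(\delta|\nabla v|)$. The Fourier supports of $b$ and $v$ are disjoint, so this term is $O(\delta X)$.

Altogether $|I|\ls\delta X+\ell Y$, and \eqref{i2} completes the proof. \qed

\appendix

\section{Elementary bounds}\label{A:el}

Throughout this appendix, $\V,\E<\infty$ and $g\in H^{N+1}$ with $\norm{\nabla g}_\infty\le1$. We use standard facts on sets of finite perimeter from \cite{AFP,Mag}.

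\begin{lemma}
Let $\Xi$ be a $C^1$ vector field that is bounded together with its gradient and vanishes for large $|x|$. Then
\begin{equation}\label{GG}
\int_\Gamma\Xi\cdot n\dS=\int_{\R^d}(\Xi\cdot\bn s)(x,g)\dx-\int\omega\Div\Xi ,
\end{equation}
and, if \eqref{GT} holds,
\begin{equation}\label{GT2}
\int_\Gamma\Pi(n):\bn\Xi\dS=\int\omega\Div(f\Xi)-\int_{\R^d}(f\,\Xi\cdot\bn s)(x,g)\dx .
\end{equation}
For Borel functions $\phi$ on $\R^d$ and $\psi$ on $\R^{d+1}$,
\begin{gather}
\int_\Gamma|\phi|\dS\ls\norm\phi_1+\E_g\sup|\phi|,\qquad\int_\Gamma(|s|\wedge1)^2\dS\ls X_g,\label{surf}\\
\int|\omega\psi|\ls\B_g^{\frac12}\big(\norm\psi_2+\norm{\partial_z\psi}_2\big),\label{tr1}\\
\int|\omega\phi|\ls\B_g^{\frac12}\norm\phi_2+\B_g\norm\phi_\infty.\label{tr2}
\end{gather}
\end{lemma}

\begin{proof}
For $0\le\phi\in C_c^\infty(\R^d)$, the Gauss--Green formula and $\V<\infty$ show that $\int_\Gamma\phi\,\eta(z/R)n_z\dS\to\int_{\R^d}\phi\dx$ as $R\to\infty$. Since $\E<\infty$, the measure $S$ is thus finite on vertical cylinders. Now \eqref{GG} and \eqref{GT2} follow by testing with $\eta(z/R)\Xi$ and letting $R\to\infty$.

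As $\nu_z\ge1/\sqrt2$, we have
\begin{equation}\label{point}
1\le2n_z+C(1-n\cdot\nu).
\end{equation}
By \eqref{GG}, the projection of $n_z\dS$ onto $\R^d$ is Lebesgue measure. This gives the first bound in \eqref{surf}. For the second, multiply \eqref{point} by $F=\eta(|x|/R)\,s^2/(1+s^2)$, apply \eqref{GG} to $Fe_z$, and let $R\to\infty$.

On $\{|s|>1\}$, the bounds \eqref{tr1} and \eqref{tr2} are immediate. On $\{|s|\le1\}$ they follow from Cauchy--Schwarz in $x$ and the one-dimensional inequalities
\[
\Big(\int_{|s|\le1}|\omega|\dz\Big)^2\le4\int_{|s|\le1}|\omega s|\dz,\qquad\sup_z\psi^2\le\int_\R\big(\psi^2+(\partial_z\psi)^2\big)\dz .\qedhere
\]
\end{proof}

The next lemma is a global version of the classical Lipschitz approximation; compare \cite[Chapter~23]{Mag}. It uses no information on the curvature.

\begin{lemma}\label{l:lip}
There is $a:\R^d\to\R$ with $\norm{\nabla a}_\infty\ls1$ such that, with $\Sigma:=\Omega\triangle\{s>a\}$,
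\begin{equation}\label{lip1}
\norm{\nabla a}_2^2+S(\{s\ne a\})\ls\E_g,\qquad|\Sigma|\ls\E_g^{\frac{d+1}d}.
\end{equation}
For every $v\in H^{N+1}$,
\begin{equation}\label{lip2}
\E_{g+v}\ls\E_g+\norm{\nabla v}_2^2,\qquad\B_{g+v}\le\norm{a-v}_2^2+|\Sigma| .
\end{equation}
If $X_g$ is below a dimensional constant, then $\norm a_\infty\le\frac12$ and $\norm a_{H^1}^2\ls X_g$.
\end{lemma}

\begin{proof}
Let $\mu$ and $\alpha$ be the projections of $(1-n\cdot\nu)\dS$ and $S$ onto $\R^d$. By \eqref{point}, $\alpha\le2\dx+C\mu$. By \eqref{GG}, $\nabla(h-g)$ is the projection of $-(n'+n_z\nabla g)\dS$. Since $|n'+n_z\nabla g|\ls|n-\nu|$, every ball $B$ satisfies
\begin{equation}\label{CS}
|\nabla(h-g)|(B)^2\ls\mu(B)\,\alpha(B).
\end{equation}

Let $K$ be the set where the maximal function of $\mu$ is at most a small dimensional constant. Then $|K^c|+\alpha(K^c)\ls\E_g$, and the restriction of $\alpha$ to $K$ is at most $\frac52\dx$. For almost every $x$, the points of $\Gamma$ above $x$ are the jump points of $\one_\Omega(x,\cdot)$. By the area formula, there are at most two of them for almost every $x\in K$. Their number is odd because $\chi(x,\cdot)\in L^1$. So there is exactly one, at height $h(x)$.

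By \eqref{CS}, the maximal function of $|\nabla(h-g)|$ is bounded on $K$ by a dimensional constant. Hence $h-g$ agrees almost everywhere on $K$ with a Lipschitz function $a$ on $\R^d$ with $\norm{\nabla a}_\infty\ls1$. Differentiating \eqref{CS} gives $\int_K|\nabla a|^2\dx\ls\E_g$, and on $K^c$ we use the Lipschitz bound. Above $K$, the graph of $g+a$ and $\Gamma$ agree up to a set of zero area. Their symmetric difference therefore has area $O(\E_g)$, and this area is the perimeter of $\Sigma$. The complement of $\Sigma$ has infinite volume, so the isoperimetric inequality completes the proof of \eqref{lip1}.

The first bound in \eqref{lip2} follows from \eqref{surf}, because the two normals differ by $O(|\nabla v|\wedge1)$. The second follows by comparing $\Omega$ with $\{s>a\}$. The same comparison gives $\int_{\R^d}(a^2\wedge|a|)\dx\ls\B_g+|\Sigma|$. As $a$ is Lipschitz, the last assertion follows.
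\end{proof}

\section{Smooth solutions of small slope}\label{A:sm}

We prove Lemma~\ref{l:sm} by a contraction argument. Analyticity comes from Angenent's parameter trick \cite{Ang}. We shift time so that the interval is $I=[0,T]$ with $T\le3$.

\medskip\noindent\textbf{Step 1: The elliptic problem.} Put $p=\nabla g$ and $\Phi(x,s)=\varphi(x,s+g(x))$. Then \eqref{strong} becomes
\[
\Phi(\cdot,0)=\kappa,\qquad\int A(p)\bn\Phi\cdot\bn\phi=\int_{\R^d}\partial_tg\;\phi(x,0)\dx,\qquad A(p):=\begin{pmatrix}\Id&-p\\-p^T&1+p\cdot p\end{pmatrix}.
\]
Let $d/2<k\le N$ be an integer. Given $\kappa\in H^{k+1/2}$ and a field $F\in L^2(\R_s;H^k)$, there are unique $\Phi\in\dot H^1$ and $V\in H^{k-1/2}$ with $\Phi(\cdot,0)=\kappa$ and $\int(\bn\Phi+F)\cdot\bn\phi=\int_{\R^d}V\phi(x,0)\dx$ for all test functions $\phi$. They satisfy
\[
\norm{\bn\Phi}_{L^2(\R;H^k)}+\norm V_{H^{k-1/2}}\ls\norm\kappa_{H^{k+1/2}}+\norm F_{L^2(\R;H^k)}.
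\]
Indeed, with $0$ in place of $k$ this follows from the Lax--Milgram and trace theorems, and the problem commutes with Fourier multipliers in $x$.

Now take $F=(A(p)-\Id)\bn\Phi$. Since $H^k$ is an algebra, a Neumann series solves the resulting problem for all small complex-valued $p\in H^k$. The linear maps $\kappa\mapsto\bn\Phi$ and $\kappa\mapsto V=:\Lambda(p)\kappa$ depend holomorphically on $p$ in the above norms, and $\Lambda(0)=2|\nabla|$.

\medskip\noindent\textbf{Step 2: Contraction.} The evolution reads
\[
\partial_tg+2|\nabla|^3g=\mathcal N(\nabla g),\qquad\mathcal N(p):=\Lambda(p)\Div\frac p{\sqrt{1+p\cdot p}}-2|\nabla|\Div p .
\]
The space $Z:=C(I;H^N)\cap L^2(I;H^{N+3/2})$ is an algebra, by the product estimate $\norm{p\tilde p}_{H^r}\ls\norm p_\infty\norm{\tilde p}_{H^r}+\norm p_{H^r}\norm{\tilde p}_\infty$. So $\mathcal N$ is holomorphic from a ball in $Z$ to $L^2(I;H^{N-1/2})$, and it vanishes to second order at $0$. By the energy estimate, solutions of $\partial_tg+2|\nabla|^3g=F$ with datum $g^0$ satisfy
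\[
\norm{\nabla g}_Z+\norm{\partial_tg}_{L^2(I;H^{N-1/2})}\ls\norm{\nabla g^0}_{H^N}+\norm F_{L^2(I;H^{N-1/2})},
\]
uniformly for $T\le3$. The contraction principle gives a solution with $\norm{\nabla g}_Z\ls\norm{\nabla g^0}_{H^N}$. It is unique among those with $\nabla g$ in a fixed small ball of $Z$, which implies compatibility with restarting. The same estimate for differences, together with $g(t)=g^0+\int_0^t\partial_tg$, gives the second bound in \eqref{sm1}.

\medskip\noindent\textbf{Step 3: Analyticity.} For small $(\lambda,y)\in\mathbb C\times\mathbb C^d$, the same contraction solves
\[
\partial_tg^{\lambda,y}=(1+\lambda)\big(\mathcal N(\nabla g^{\lambda,y})-2|\nabla|^3g^{\lambda,y}\big)+y\cdot\nabla g^{\lambda,y},\qquad g^{\lambda,y}(0)=g^0 .
\]
The solution obeys the same bound and is holomorphic in the parameters. For small real parameters, uniqueness gives $g^{\lambda,y}(x,t)=g(x+ty,(1+\lambda)t)$ on the common time interval. So $g$ is real analytic for $0<t<T$, and Cauchy's estimates in $y$ give the first bound in \eqref{sm1}.

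\medskip\noindent\textbf{Step 4: Bounds on the potential.} At a time with $\norm{\nabla g}_{H^N}\le\delta$, all norms of $\nabla g$, $\partial_tg$, $\kappa$, and $\Phi$ in this step are $O(\delta)$. Step~1 with $k=N-2$ gives $\partial_tg\in C(I;H^{N-3})$. Thus $\nabla g\in C^1(I;H^{N-4})$ and $\kappa\in C^1(I;H^{N-5})$. Step~1 with $k=N-6$ now gives $\bn\Phi\in C^1(I;L^2(\R;H^{N-6}))$. For $s\ne0$, the equation expresses $\partial_s^2\Phi$ through $\bn\Phi$ and its tangential derivatives. Therefore
\[
\bn\Phi,\ \partial_t\bn\Phi\in H^1(\R_\pm;H^{N-7})\subset L^\infty(\R_\pm;W^{1,\infty}(\R^d)),
\]
because $N-7>d/2+1$. The functions $\Phi$ and $\partial_t\Phi$ are Lipschitz and belong to $L^q$, so they are bounded. With $\partial_t\varphi=\partial_t\Phi-\partial_tg\,\partial_s\Phi$, we obtain \eqref{sm2}. Since $\Phi(\cdot,0)=\kappa\in C^1(I;L^2)$, integration in $s$ also gives the last assertion of the lemma. Finally, $(\partial_t+\xi\cdot\bn)s=0$ implies
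\[
(\partial_t+\xi\cdot\bn)(\varphi-\kappa)=(\partial_t+\xi'\cdot\nabla)\big(\Phi(x,s)-\Phi(x,0)\big),
\]
with $s$ held fixed on the right. This yields \eqref{sm3}. \qed

\begin{thebibliography}{99}

\bibitem{ABP} D.~Albritton, T.~Barker, and C.~Prange, \emph{Epsilon regularity for the Navier--Stokes equations via weak-strong uniqueness}, arXiv:2211.16188.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Ang} S.~B.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem{AJJ} V.~Arya, S.~Jeon, and V.~Julin, \emph{Eventual regularity of the volume-preserving mean curvature flow in three and two dimensions}, arXiv:2603.24091.

\bibitem{COW} O.~Chugreeva, F.~Otto, and M.~G.~Westdickenberg, \emph{Relaxation to a planar interface in the Mullins--Sekerka problem}, Interfaces Free Bound. 21 (2019), 21--40.

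\bibitem{DK} D.~De Gennaro and A.~Kubin, \emph{Dynamical stability for the periodic modified Mullins--Sekerka flow}, arXiv:2609.37201.

\bibitem{EMM} J.~Escher, A.-V.~Matioc, and B.-V.~Matioc, \emph{The Mullins--Sekerka problem via the method of potentials}, arXiv:2308.06083.

\bibitem{FHLS} J.~Fischer, S.~Hensel, T.~Laux, and T.~M.~Simon, \emph{A weak-strong uniqueness principle for the Mullins--Sekerka equation}, arXiv:2404.02682.

\bibitem{HS} S.~Hensel and K.~Stinson, \emph{Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow}, Arch. Ration. Mech. Anal. 248 (2024), Paper No.~8.

\bibitem{JMOS} V.~Julin, M.~Morini, F.~Oronzio, and E.~Spadaro, \emph{A sharp quantitative Alexandrov inequality and applications to volume preserving geometric flows in 3D}, arXiv:2406.17691.

\bibitem{JMPS} V.~Julin, M.~Morini, M.~Ponsiglione, and E.~Spadaro, \emph{The asymptotics of the area-preserving mean curvature and the Mullins--Sekerka flow in two dimensions}, Math. Ann., doi:10.1007/s00208-022-02497-3.

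\bibitem{LS} S.~Luckhaus and T.~Sturzenhecker, \emph{Implicit time discretization for the mean curvature flow equation}, Calc. Var. Partial Differential Equations 3 (1995), 253--271.

\bibitem{Mag} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{OSW} F.~Otto, R.~Schubert, and M.~G.~Westdickenberg, \emph{Convergence to the planar interface for a nonlocal free-boundary evolution}, Comm. Pure Appl. Math. 78 (2025), 161--208; arXiv:2309.14215.

\bibitem{Sch} R.~Sch\"atzle, \emph{Hypersurfaces with mean curvature given by an ambient Sobolev function}, J. Differential Geom. 58 (2001), 371--420.

\bibitem{SWW} W.~Shi, M.~G.~Westdickenberg, and M.~Westdickenberg, \emph{Sharp convergence to the half-space for Mullins--Sekerka in the plane}, arXiv:2511.23270.

\bibitem{Sil} L.~Silvestre, \emph{Eventual regularization for the slightly supercritical quasi-geostrophic equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 693--704.

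\bibitem{Sim} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, Canberra, 1983.

\end{thebibliography}

\end{document}
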